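\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbf K}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\WW}{\mathcal W}
\newcommand{\DD}{\mathcal D}
\newcommand{\MM}{\mathcal M}
\newcommand{\XX}{\mathcal X}
\newcommand{\YY}{\mathcal Y}
\newcommand{\wt}{\widetilde}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\bs}{\backslash}
\def\<{\langle}
\def\>{\rangle}

\begin{document}
\title{Fourier coefficients of theta functions on odd covers of orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Szpruch's thesis \cite{Sz} carries the Langlands--Shahidi method over to the double cover of the symplectic group. It rests on the uniqueness of Whittaker models, and it points out that this property is lost on general covers. The constant terms of Eisenstein series survive the loss; see \cite{Gao}. Their other Fourier coefficients cease to be Euler products. The oldest question affected by this goes back to Kubota \cite{Ku}: what are the Fourier coefficients of the higher theta functions?

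Patterson \cite{Pa} answered it for the cubic cover of $GL_2$. Kazhdan and Patterson \cite{KP} treated the covers of $GL_m$ whose theta representation has a unique Whittaker model; see \cite{Gao2} for other groups. Beyond these cases the literature consists mostly of conjectures, numerical work and partial results, in degrees four and six; see \cite{EP}, \cite{CFH}, \cite{BH} and \cite{FG2}.

We determine the size of the top Fourier coefficients of the theta functions on the $N$-fold cover of $SO_{N+2}$, for every odd $N\ge3$. These coefficients are indexed by the quadratic extensions $K$ of the ground field. The local spaces of functionals have dimension at least $N$ at half of the places, and the answer is not an Euler product. The square of the absolute value of the coefficient has exactly the order of magnitude of the $N$-torsion in the class group of $K$.

\subsection{Main results}
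Let $N=2r+1\ge3$ and put $n=r+1$. Let $F$ be a number field containing the group $\mu_N$ of $N$-th roots of unity, let $\psi$ be a non-trivial character of $F\bs\A$, and let $S$ be a sufficiently large finite set of places; see Section \ref{not}. Let $W$ be the quadratic space with basis $z_1,\dots,z_n,z_0,z_n^*,\dots,z_1^*$ and non-zero products $(z_i,z_i^*)=(z_0,z_0)=1$. Put $H=SO(W)$ and let $\wt H$ be its $N$-fold cover.

For $v\notin S$ the genuine spherical Hecke algebra $\HH_v$ of $\wt H$ is isomorphic to that of $H$. Let $\omega_v$ be the character which corresponds to the trivial representation. Let $\Theta$ be the space of genuine square-integrable functions on $H(F)\bs\wt H(\A)$ which are unramified outside $S$ and on which each $\HH_v$ acts by $\omega_v$. A {\it theta function} is a smooth vector in $\Theta$. Thus, as in \cite{FG1}, theta functions are recognized by their unramified components. The usual residues of Eisenstein series are among them.

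Let $\DD$ be the set of squarefree non-squares in $\OO_S$. The fields $K_a=F(\sqrt a)$, $a\in\DD$, are all the quadratic extensions of $F$. Put
$$w=z_n+\tfrac a2z_n^*,\qquad V_0=\<z_0,\ z_n-\tfrac a2z_n^*\>,\qquad T=T_a=SO(V_0).$$
Then $T$ is the norm one torus of $K_a$. Let $U$ be the unipotent radical of the stabilizer in $H$ of the flag $\<z_1\>\subset\dots\subset\<z_1,\dots,z_r\>$, and let
$$\psi_a(u)=\psi\Bigl(\sum_{i<r}(uz_{i+1},z_i^*)+(uw,z_r^*)\Bigr),\qquad
B_a\varphi(h)=\int_{U(F)\bs U(\A)}\varphi(uh)\psi_a^{-1}(u)\,du .$$
This is the Fourier coefficient attached to the nilpotent orbit $(N,1,1)$, the largest orbit that a theta function can support.

It remains to fix the point of evaluation at $S$. The set $\DD$ falls into finitely many classes modulo $(F_S^\times)^{2N}$. Choose an element $a_0$ in each class, and write $a=a_0c^2$ with $c\in(F_S^\times)^N$. Let $g_a\in\wt H(F_S)$ lie above the diagonal element which multiplies $z_1,\dots,z_n$ by $c^{-1}$. For $t\in\wt T(\A)$ define
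$$A_\varphi(a,t)=|c|^{r(r+2)/2}B_a\varphi(tg_a),\qquad A_\varphi(a)=A_\varphi(a,1).$$
The first factor is the usual one, $\delta_U^{-1/2}(g_a)$.

\medskip
{\large\bf Theorem A.} Every theta function satisfies $|A_\varphi(a)|^2\ll_\varphi\#\Cl(K_a)[N]$. There are theta functions $\varphi_1,\dots,\varphi_d$ and constants $C_1,C_2>0$ such that for all $a\in\DD$
$$C_1\,\#\Cl(K_a)[N]\ \le\ \sum_{j=1}^d|A_{\varphi_j}(a)|^2\ \le\ C_2\,\#\Cl(K_a)[N].$$
See Section \ref{last}.

\medskip
This comes from an exact formula. Let $\Cl_S(K_a)$ be the class group of the $S$-integers of $K_a$, and let $\rho$ denote right translation.

\medskip
{\large\bf Theorem B.} If $\varphi$ is a theta function, then $A_\varphi(a,t)=0$ unless the class of $t$ in $\Cl_S(K_a)$ is an $N$-th power. For each $a_0$ there is a non-zero positive semi-definite Hermitian form $Q$ on $C_c^\infty(\wt H(F_S))$ such that for all $a$ in the class of $a_0$
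$$\sum_\varphi\ \operatorname*{mean}_{t\in T(F_S)/T(F_S)^N}|A_{\rho(\kappa)\varphi}(a,t)|^2=Q(\kappa)\,\mathcal E(a)\,\#\Cl_S(K_a)[N].$$
Here $\varphi$ runs over an orthonormal basis of $\Theta$, and $\mathcal E(a)$ is the Euler product \eqref{euler}. Its factors are positive and equal $1+O(q_v^{-5/2})$ uniformly in $a$. See Section \ref{last}.

\medskip
The main tool is a Fourier coefficient of an Eisenstein series which produces an $L$-function without any uniqueness of models on $\wt H$.

\medskip
{\large\bf Theorem C.} Let $P_\Phi$ be a Poincar\'e series on $\wt H$ attached to $(TU,\psi_a)$, as in Section \ref{eis}. There is an Eisenstein series on the $N$-fold cover of $SO_{2N+2}$ with a Fourier coefficient equal, up to a scalar Euler product, to $L^S(s+\frac12)P_\Phi$. Here $L^S$ is the standard $L$-function, regarded as a Dirichlet series of Hecke operators. See Theorems \ref{unram} and \ref{poinc}.

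\medskip
{\large\bf Corollary D.} The bound $A_\varphi(a)\ll_{\varphi,\epsilon}|a|_S^\epsilon$ holds for all theta functions if and only if $\#\Cl(K)[N]\ll_\epsilon|\mathrm{disc}\,K|^\epsilon$ for all quadratic extensions $K$ of $F$. Unconditionally, $A_\varphi(a)\ll_{\varphi,\epsilon}|a|_S^{1/4+\epsilon}$ for every $N$.

\medskip
So the Ramanujan bound for these theta functions is equivalent to the torsion conjecture for quadratic extensions; see \cite{EV} and \cite{FSW} for that conjecture. We do not prove it. We also do not determine the argument of $A_\varphi(a)$, or decide whether $\Theta$ is spanned by residues.

\subsection{An outline of the paper}
Sections \ref{not}--\ref{rep} are preliminary. The class group enters in Lemma \ref{torus}, since the cover of $T$ is a Heisenberg group. That lemma reduces our problem to finding the norm of $B_a\varphi$ on $T(F)\bs T(\A)$.

Section \ref{loc} contains the local identity behind Theorem C. The integral is the analog of the one in \cite{GPSR}, and its reduction to a functional equation for $GL_N\times GL_1$ follows an idea of Soudry \cite{So}. The use of the theta representation of $GL_N$ to generate $L$-functions on $N$-fold covers originates with Bump and Hoffstein; see \cite{BF}, \cite{Gi} and \cite{Ka}.

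In Section \ref{eis} we take the residue of the Eisenstein series and compute two successive Fourier coefficients of it. The result is an Euler product. This is modeled on the descent method \cite{GRS} and its use by Lapid and Mao \cite{LM}. Descents of theta representations were introduced by Friedberg and Ginzburg \cite{FG2}.

In Section \ref{last} we compute the same residue spectrally. On any unitary representation the Hecke operators are dominated by their eigenvalues on $\Theta$. This lets us approach the pole inside $L^2$, so no period has to be regularized. Comparing the two computations gives Theorem B.

\section{General notations}\label{not}
We fix an embedding $\mu_N\subset\C^\times$. For an algebraic group $X$ we write $X_v=X(F_v)$, $X_S=X(F_S)$ and $[X]=X(F)\bs X(\A)$. A compact $[X]$ has volume one. At a finite place $\OO$, $\varpi$ and $q$ have their usual meaning. The quadratic character of $K_a/F$ is $\chi_a$.

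The set $S$ contains the places above $2N\infty$. It is so large that $\OO_S$ is principal and that, for $v\notin S$, $\psi_v$ has conductor $\OO$ and the Whittaker functional of the representation $\tau_v$ of Section \ref{thetarep} is non-zero on the spherical vector. These conditions do not involve $a$.

For vectors $p,p'$ in a quadratic space, $p\wedge p'$ is the endomorphism $z\mapsto(p',z)p-(p,z)p'$. We identify a space of nilpotent endomorphisms with its exponential.

We use {\it root exchange} in the following form; see Lemma 7.1 and Corollary 7.1 of \cite{GRS}. Let $\chi$ be a character of a unipotent group $C$. Let $\XX$ and $\YY$ be abelian unipotent groups which normalize $(C,\chi)$, have commutator in $C$, and are put in duality by $\chi([\cdot,\cdot])$. Then the $\chi$-coefficient along $C\XX$ is the integral over $\XX(\A)$ of the $\chi$-coefficient along $C\YY$. One vanishes on a representation if and only if the other does. Locally the same integral identifies the two twisted Jacquet modules. Only unipotent groups intervene, so this holds on covers.

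\section{The covering groups}
We fix $a\in\DD$ and introduce a larger orthogonal group depending on $a$. We then describe the covers, and the automorphic functions on the cover of $T$.

\subsection{The orthogonal groups}\label{groups}
Let
$$V=W\oplus\<e\>\oplus Y\oplus Y^*,\qquad (e,e)=-a,\qquad G=SO(V),$$
where $Y$ and $Y^*$ are isotropic with dual bases $y_1,\dots,y_r$ and $y_1^*,\dots,y_r^*$. So $\dim V=2N+2$. Let $U'$ be the unipotent radical of the stabilizer of $\<y_1\>\subset\dots\subset Y$, with the character
\begin{equation}\label{psi'}
\psi'(u)=\psi\Bigl(\sum_{i<r}(uy_i^*,y_{i+1})-a^{-1}(uy_r^*,e)\Bigr).
\end{equation}
The group $H$ normalizes $(U',\psi')$. We write $B'$ for the Fourier coefficient along $(U',\psi')$, restricted to $H$. Put $R=TU$.

The vectors
$$(x_1,\dots,x_N)=(z_1,\dots,z_r,\ e+w,\ y_r^*,\dots,y_1^*)$$
span an isotropic space $Z$. Let $P$ be its stabilizer in $G$ and let $U_P$ be the unipotent radical of $P$. Since $Z^\perp/Z\simeq V_0$, we have $P/U_P=GL_N\times T$. The following facts are read off from the definitions.

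The group $U'\cap P$ maps onto the upper unipotent matrices supported in the last $r$ columns. The group $H\cap P$ maps onto the product of $T$ with the mirabolic subgroup of $GL_n\subset GL_N$, and $R$ is the preimage of the product of $T$ with the upper unipotent matrices. Both $\psi'$ and $\psi_a$ agree with the standard Whittaker character of $GL_N$. By Witt's theorem the $U'H$-orbit of $Z$, over $F$ or over $F_v$, consists of the isotropic $N$-planes $Z'$ such that $Z'+Y^\perp=V$ and $Z'\cap Y^\perp\not\perp e$. So $PU'H$ is open.

Our bases span $\OO_S$-lattices in $W$ and $V$. For $v\notin S$ let $\K_v\subset\K_v^G$ be their stabilizers in $H_v\subset G_v$. The lattice in $V$ is the orthogonal sum of $\OO_Sz_0$, of $\OO_S(e+az_n^*)$, and of the unimodular lattice spanned by the $x_i$ and by $z_1^*,\dots,z_n^*,y_r,\dots,y_1$. Since $a$ is squarefree it is maximal, and $G_v=P_v\K_v^G$. This includes the places which divide $a$.

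\subsection{The covers}
All our covers are restrictions of the $N$-fold metaplectic cover of $SL(V)$. They split canonically over rational points, over unipotent subgroups and over $\K_v^G$, $v\notin S$. The blocks of a Levi subgroup commute; see \cite{BLS}. By Section 0.1 of \cite{KP}, the commutator on $T\subset K_a^\times$ is the Hilbert symbol of $K_a$ or its inverse, and the commutator of a scalar $z\in GL_N$ with $g\in GL_N$ is $(z,\det g)^{\pm2}$.

Let $t$ lie in $T$ or in a diagonal torus, and let $\tilde t$ be a lift. As $N$ is odd, $\tilde t^N$ depends only on $t^N$, and this defines a splitting over the $N$-th powers. It is central in the cover of the torus and commutes with conjugation. We always lift $N$-th powers in this way.

\subsection{The cover of $T$}
Let $\xi$ be the space of smooth genuine functions on $\wt T(\A)$ which are left invariant under $T(F)T(\A)^N$. Let $\xi^\K$ be the subspace fixed by $T_\K=\prod_{v\notin S}(T_v\cap\K_v)$.

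\begin{lem}\label{torus}
The representation $\xi=\otimes\xi_v$ is irreducible, and for $v\notin S$ the space $\xi_v$ has a unique line $\C\eta_v$ fixed by $T_v\cap\K_v$. A function $\eta\in\xi^\K$ vanishes at $t$ unless the class of $t$ in $\Cl_S(K_a)$ is an $N$-th power, and
$$\operatorname*{mean}_{t\in T_S/T_S^N}|\eta(t)|^2=\#\Cl_S(K_a)[N]\cdot\int_{[T]}|\eta|^2 .$$
\end{lem}
\begin{proof}
Write $K=K_a$. The Hilbert symbol makes $\A_K^\times/\A_K^{\times N}$ self-dual, and the image of $K^\times$ is its own annihilator. The symbol is Galois invariant and $N$ is odd. Hence the same holds for the minus part, which is $T(\A)/T(\A)^N$, and the image of $T(F)$ in it. For $v\notin S$ the image of $T_v\cap\K_v$ is maximal isotropic in $T_v/T_v^N$. The first assertion is now the Stone--von Neumann theorem.

Since $\OO_S$ is principal, $\Cl_S(K)/N$ equals its minus part. Therefore it is the quotient of $T(\A)$ by $T^0=T(F)T(\A)^NT_\K T_S$. Consider the group of relations $\gamma\,t^Nk=1$ with $\gamma\in T(F)$ and $k\in T_\K$. The product of the three lifts is a character of this group with values in $\mu_N$. The element of $H$ which fixes $z_0$ and is $-1$ on $z_0^\perp$ is rational, lies in every $\K_v$, and inverts $T$. It preserves the three splittings. So the character equals its inverse, and is trivial.

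It follows that $\xi^\K$ contains a non-zero function supported above $T^0$. As $\xi^\K$ is irreducible under $\wt T_S$, all its elements are supported there. The formula follows, since $T^0$ has index $\#\Cl_S(K)[N]$.
\end{proof}

\section{Some facts from the representation theory of the covers}\label{rep}
We need bounds for Hecke operators on unitary representations, and the fact that theta representations are small.

\subsection{Hecke algebras}
Let $v\notin S$, and let $I\subset\K_v$ be the Iwahori subgroup attached to the upper Borel subgroup. The genuine Iwahori--Hecke algebra of $\wt H_v$ has a Bernstein presentation with generators $T_1,\dots,T_n$ and $\theta_\lambda$, $\lambda\in\mathbb Z^n$. For dominant $\lambda$ the element $\theta_\lambda$ acts as $\delta^{-1/2}(\varpi^{N\lambda})$ times $\varpi^{N\lambda}$, followed by averaging over $I$. The relations are those of the Iwahori--Hecke algebra of the linear group $H_v$; see \cite{Sa}, \cite{McN} and Theorem 3.1 of \cite{DGW}. We identify the two algebras.

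In particular $\HH_v$ is the algebra of Weyl invariant Laurent polynomials in Satake parameters $\beta_1,\dots,\beta_n$. The character $\omega_v$ is the point $\beta_i=q^{\varrho_i}$, where $\varrho=(n-\frac12,\dots,\frac12)$. Define $\Lambda(X)\in\HH_v[X]$ and $h_k\in\HH_v$ by
$$\Lambda(X)=\prod_{i=1}^n(1-X\beta_i)(1-X\beta_i^{-1}),\qquad\Lambda(X)^{-1}=\sum_{k\ge0}h_kX^k .$$
Write $\theta_1=\theta_{(1,0,\dots,0)}$.

\begin{lem}\label{hecke}
1. On any unitary representation, $\|h_k\|\le\omega_v(h_k)$.\\
2. If $\Lambda(q^{n-1/2})$ vanishes on an irreducible unitary unramified representation, then $\HH_v$ acts on it by $\omega_v$.\\
3. If $\theta_1$ acts by $q^{n-1/2}$ on a $\K_v$-fixed vector of a smooth representation, then every $\theta_\lambda$ acts on it by $q^{\<\lambda,\varrho\>}$.
\end{lem}
\begin{proof}
In the linear algebra $\theta_1=q^{1/2-n}T_s\iota$. Here $T_s=T_1\cdots T_n\cdots T_1$ belongs to the reflection $s$ in the first coordinate, and $\iota$ is the element of length zero, with $\iota^2=1$. The algebra is generated by $\iota$ and the $T_i$.

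In the cover $\iota$ is supported on the single double coset of $s\varpi^{(N,0,\dots,0)}$, because lengths add. This double coset is its own inverse, so $\iota^*$ is a multiple of $\iota$. On a unitary representation $\iota$ is therefore a normal involution, and has norm one. The $T_i$ are self-adjoint with eigenvalues $q$ and $-1$. Hence a non-negative function on the linear group acts with norm at most its value on the trivial representation. The function $h_k$ is non-negative by \cite{Kato} and \cite{Lu}. This proves 1.

An irreducible unramified representation embeds in the antidominant principal series with its Satake parameter. So it contains an eigenvector $\phi$ of $\theta_1$ whose eigenvalue has absolute value $\max|\beta_i^{\pm1}|$. In 2 this is at least $q^{n-1/2}$, which is our bound for the norm of $\theta_1$. Equality forces $T_i\iota\phi=q\,\iota\phi$ for all $i$, and then $\iota\phi=\pm\phi$. The Satake parameter is thus $\pm(q^{\varrho_i})$. One of its coordinates is positive, so the sign is $+$.

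In 3 we have $T_s\iota\phi=q^{2n-1}\phi=T_s\phi$. So $\iota\phi=\phi$, and $\phi$ spans the trivial character.
\end{proof}

\subsection{Theta representations}\label{thetarep}
Since $N$ is odd, our cover of $GL_N$ is, up to an automorphism of $\mu_N$, the Kazhdan--Patterson cover whose twisting parameter is $-\frac12$ modulo $N$. Let $\tau=\otimes\tau_v$ be its theta representation. It is the residue of the Borel Eisenstein series whose inducing data are given on $N$-th powers by $\prod|t_i|^{(n-i)/N}$. By Theorems I.2.9, II.2.1 and II.2.5 of \cite{KP}, it is irreducible and globally generic, and each $\tau_v$ has a unique Whittaker functional. At a finite place its normalized Jacquet module along the Borel subgroup is irreducible, and $N$-th powers act on it by $\prod|t_i|^{-(n-i)/N}$. See also \cite{Ka}.

For a split space $V'$ of dimension $m$ over $F_v$, $v\notin S$, let $\theta_{V'}$ be the Langlands quotient with the exponents $(\frac m2-i)/N$. Its Jacquet module along the Borel subgroup is again irreducible, with the opposite exponents; see \cite{Gao2}. The algebra $\HH_v$ acts on $\theta_W$ by $\omega_v$.

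For almost all $v$ the wave front sets of these representations are computed in \cite{KOW}; see \cite{GLT} for the partitions. They are $(N,1,1)$ for $m=N+2$ and $(N,N,1,1)$ for $m=2N+2$. By \cite{Pat} it follows that
\begin{equation}\label{small}
\begin{gathered}
\theta_{V'}\text{ has no generalized Whittaker model for an orbit}\\
\text{with a Jordan block of size greater than }N .
\end{gathered}
\end{equation}
Call $v\notin S$ {\it good} if it splits in $K_a$ and \eqref{small} holds for $V'=V$ and $V'=W$. Almost all split places are good.

\begin{lem}\label{jacq}
Let $v$ be good.\\
1. Consider the coinvariants of $(\theta_V)_{U',\psi'}$ under the unipotent radical of the stabilizer of $\<z_1\>$ in $H$. The diagonal element which multiplies $z_1$ by an $N$-th power $b$ acts on them by $|b|^r$.\\
2. The group $T_v^N$ acts trivially on $(\theta_W)_{U,\psi_a}$.
\end{lem}
\begin{proof}
Put $y^*_{r+1}=e$. For $i=r,\dots,1$ exchange $y_i\wedge z_1^*$ with $z_1\wedge y_{i+1}^*$. The new group contains the unipotent radical of the stabilizer of $\<z_1\>$ in $G$, except for $z_1\wedge y_1^*$. A non-trivial character of this root group would give a model for the orbit $(N+2,1,\dots,1)$. By \eqref{small} the root group acts trivially.

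We thus obtain a quotient of the ordinary Jacquet module. On it $b$ acts by $|b|^{(m-2)r/N}=|b|^{2r}$. Each of the $r$ exchanges contributes the Jacobian $|b|^{-1}$. This proves 1. For 2 we replace $V,y_i,e,z_1$ by $W,z_i,w$ and an isotropic vector of $V_0$. Now $m=N+2$, and the exponent is $r-r=0$.
\end{proof}

\section{Unramified computations}\label{loc}
Let $I(s)$ be the representation of $\wt G$ obtained by normalized induction from $\tau|\det|^{s/N}\otimes\xi$ on $\wt P$. Note that $\delta_P^{1/2}=|\det|^n$. In this section we work at one place $v$. For $f\in I_v(s)$ let $\WW_f(g)\in\xi_v$ be the result of applying the Whittaker functional of $\tau_v$ to $f(g)$. For $h\in\wt H_v$ define
\begin{equation}\label{Phi}
\Phi_f(h)=\int_{(U'\cap P)\bs U'}\WW_f(uh)\,\psi'(u)^{-1}\,du .
\end{equation}
It transforms on the left under $\wt R_v$ by $\xi_v\otimes\psi_a$. Let $\MM_v$ be the space of smooth functions with this property and with compact support modulo $R_v$.

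For $v\notin S$ let $\Phi_s$ be the function \eqref{Phi} for the spherical $f$ with $\WW_f(1)=\eta_v$. Let $\Phi^\circ\in\MM_v$ be the $\K_v$-invariant function supported above $R_v\K_v$ with $\Phi^\circ(1)=\eta_v$. We identify $\C\eta_v$ with $\C$. Our aim is to express $\Phi_s$ through $\Phi^\circ$.

\subsection{The support of the integral}
Put $\ell_k(g)=\log_q\|g^{-1}(x_1\wedge\dots\wedge x_k)\|$, with the norm on $\bigwedge^kV$ given by our lattice, and $\lambda_k=\ell_k-\ell_{k-1}$. The $\lambda_k$ are the valuations of the diagonal entries in the Iwasawa decomposition. So for spherical $f$,
\begin{equation}\label{dom}
\WW_f(g)\ne0\quad\Longrightarrow\quad\lambda_1(g)\ge\dots\ge\lambda_N(g).
\end{equation}

There is a similar condition on $H$ for $v\notin S$. Modulo $U$ and $\K_v$ write $h=\mathrm{diag}(\varpi^{\lambda_1},\dots,\varpi^{\lambda_r})h_0$ with $h_0\in SO\<z_n,z_0,z_n^*\>$. A $\K_v$-invariant function which transforms by $\psi_a$ vanishes at $h$ unless
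$$\ell_1(h)=\lambda_1\ge\dots\ge\lambda_r\ge\log_q\|h_0^{-1}w\|.$$
The last term is non-negative, since $\ord(w,w)\le1$. It is zero only for $h_0\in T_v\K_v$, by Witt's theorem for primitive vectors in a unimodular lattice. Hence such a function has compact support modulo $R$ if $\ell_1$ is bounded on its support. If it lies in $\MM_v$ and $\ell_1\le0$ on its support, then it is a multiple of $\Phi^\circ$.

\begin{lem}\label{supp}
The integral \eqref{Phi} converges absolutely for all $s$. At a finite place its integrand has compact support, independently of $s$. If $v\notin S$ then $\Phi_s(1)=1$, and $\Phi_s$ is a power series in $q^{-s/N}$ with coefficients in $\MM_v$.
\end{lem}
\begin{proof}
Let $W^\flat=\<z_n,z_0,z_n^*,\dots,z_1^*\>$, so that $V=Z\oplus W^\flat\oplus Y$ over $\OO_S$. The domain of integration is represented by $Y\wedge W^\flat\oplus Y\wedge Y$, and $\psi'$ is trivial there. For $u$ in this set the vectors $u^{-1}x_i$ are in echelon form. So $\ell_k(u)\ge0$, the coordinates of $u$ are bounded by a power of $q^{\ell_N(u)}$, and they are integral if $v\notin S$ and $\ell_N(u)=0$.

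We claim that
\begin{equation}\label{key}
\ell_N(u)\ge2\ell_n(u).
\end{equation}
The isotropic space $Y'=Y\oplus\<x_1,\dots,x_n\>$ contains $A=u^{-1}\<x_1,\dots,x_n\>$. Pairing with $Y'$ kills $A$. It turns $u^{-1}x_{n+1},\dots,u^{-1}x_N$ into $r$ linear forms on $Y'$ which vanish on $A$ and have determinant $\pm1$ on $Y$. The exterior product of these forms is therefore dual to $u^{-1}(x_1\wedge\dots\wedge x_n)$ and has the same norm. Expanding the minors of $u^{-1}x_1,\dots,u^{-1}x_N$ by blocks gives \eqref{key}.

On the other hand, \eqref{dom} says that $k\mapsto\ell_k$ is concave, so that $\ell_N\le\frac Nn\ell_n$. Since $N<2n$, we get $\ell_n(u)=\ell_N(u)=0$. Thus $\Phi_s(1)=1$.

For general $f$, $h$ and finite $v$, both inequalities hold up to a bounded error, and $\ell_N(u)$ is bounded. At an archimedean place use natural logarithms and let $d=\sum_k\max(0,\lambda_{k+1}-\lambda_k)$. The same inequalities give $\ell_k(u)\ll1+d$ for all $k$. A Whittaker function has moderate growth and decreases faster than any exponential in $d$, so the integral converges.

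Finally let $v\notin S$. Then $\WW_f(uh)$ depends on $s$ only through $q^{-s\ell_N(uh)/N}$. As $uh$ fixes $y_1$, contraction with $y_1$ shows that $\lambda_N(uh)\ge0$. Hence $\ell_1(h)\le\ell_1(uh)\le\ell_N(uh)$ on the support of the integrand. This gives the last assertion.
\end{proof}

\subsection{A functional equation for $GL_N\times GL_1$}
For the rest of this section $v\notin S$. Embed $GL_1$ in the first diagonal entry of $GL_N$, and let $w_1\in GL_N(\OO)$ be the cyclic permutation which moves $x_1$ to the last position. For $\phi\in\tau_v$ with Whittaker function $\WW_\phi$, and $b\in\wt{GL}_1$, put
$$\Psi_\phi(b)=\int\WW_\phi\Bigl(\bigl(1+\sum_{k=2}^rc_kE_{k1}\bigr)b\Bigr)dc,\qquad
\Psi^*_\phi(b)=\int\WW_\phi\Bigl(w_1\bigl(1+\sum_{k=n+1}^Nc_kE_{1k}\bigr)b\Bigr)dc .$$
These are the integrands on the two sides of the functional equation of \cite{JPS}. Let $D$ be the shift $(D\Psi)(b)=\Psi(b\varpi^{-N})$.

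\begin{lem}\label{fe}
There is a constant $\gamma$ such that $(1-q^{-n}D)\Psi_\phi=(1-\gamma D^{-1})\Psi_\phi^*$ for all $\phi$ fixed by $\OO^\times\subset GL_1$.
\end{lem}
\begin{proof}
Consider the unipotent group generated by the two domains of integration and the upper unipotent matrices of $GL\<x_2,\dots,x_N\>$. Give it the Whittaker character of the latter group. Both $\Psi$ and $\Psi^*$ factor through the corresponding twisted Jacquet module. Let $\mathcal J$ be the space of $\OO^\times$-invariants in that module. It is a module over $\C[D^{\pm1}]$, and $\Psi,\Psi^*$ are linear over this ring.

By root exchange, as in Section 2 of \cite{JPS}, we have $\Psi_\phi(b)=|b|^{1-r}\WW_{\phi'}(b)$ and $\Psi^*_\phi(b)=|b|^r\WW_{\phi''}(w_1b)$ for suitable $\phi',\phi''$. The Jacquet module of $\tau_v$ has a single exponent. It follows that $(1-q^{-n}D)\Psi_\phi$ has compact support, and that so does $(1-\gamma D^{-1})\Psi^*_\phi$ for a fixed $\gamma$.

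Root exchange also identifies our Jacquet module, up to a twist, with $(\Phi^-)^{N-2}\tau_v$ in the notation of \cite{BZ}. Since the Whittaker functional of $\tau_v$ is unique, this contains the genuine part of $C_c^\infty(\wt{GL}_1)$ with finite codimension. Hence $\mathcal J$ has rank $N$.

Let $\phi_0$ be the spherical vector with $\WW_{\phi_0}(1)=1$. For it, only integral $c_k$ contribute once $b$ is moved to the left. By uniqueness, the scalar matrices act on the Whittaker functional by a character. Commuting a unit scalar past $b$ shows that $\Psi_{\phi_0}$ and $\Psi^*_{\phi_0}$ vanish unless $N\mid\ord b$. The vector $\phi_0$ spans the Iwahori invariants of $\tau_v$. So its Whittaker function is a geometric progression along dominant $N$-th powers. Therefore both sides of our identity, for $\phi_0$, are the genuine characteristic function of $\OO^\times$.

Replacing $\phi$ by its translate under $\mathrm{diag}(1,\varpi,\dots,\varpi)$ shifts $\Psi_\phi$ and $\Psi^*_\phi$ by $\varpi$, and multiplies both by the same $D$-invariant function. So the identity holds for $N$ vectors whose functions $\Psi$ are supported on different classes of $\ord b$ modulo $N$. They span a submodule of rank $N$. The difference of the two sides is a map from the quotient, a torsion module, to $C_c^\infty(\wt{GL}_1)$. Hence it is zero.
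\end{proof}

\subsection{Computation of $\Phi_s$}
Let $\sigma_v$ be the spectral measure of $\Phi^\circ$ in the unitary representation induced from $\xi_v\otimes\psi_a$. It is the probability measure with $\int\mathsf T\,d\sigma_v=(\mathsf T\Phi^\circ)(1)$ for $\mathsf T\in\HH_v$. As $R_v$ is amenable, this representation is tempered, and $|\beta_i|=1$ on the support of $\sigma_v$.

\begin{thm}\label{unram}
Let $v\notin S$ and $X=q^{-s-1/2}$. There is a polynomial $c_v$ such that
$$\Lambda(X)\Phi_s=c_v(X)\Phi^\circ,\qquad c_v(X)^{-1}=\int\Lambda(X)^{-1}d\sigma_v\quad(|X|<1).$$
\end{thm}
\begin{proof}
We work with formal Laurent series in $q^{-s/N}$. Let $W'=\<z_1,z_1^*\>^\perp\subset W$. For a $\K_v$-invariant $\Phi\in\MM_v$, for $b\in\wt{GL}_1$ acting on $z_1$, and for $h'\in\wt{SO}(W')$, put
$$J\Phi(b,h')=|b|^{N/2}\int_{z_1^*\wedge W'}\Phi(\bar ubh')\,d\bar u .$$
We have $\ell_1(bh'\bar u)\ge\ord b$, with equality only for integral $\bar u$. So the largest value of $\ell_1$ on the support of $\Phi$ is the largest value of $\ord b$ on the support of $J\Phi$. By transitivity of the Satake transform, $\Lambda(X)$ acts on $J\Phi$ as $(1-XD)(1-XD^{-1})$ times a Hecke operator in $h'$. We will show that
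\begin{equation}\label{goal}
(1-XD)J\Phi_s(b,h')=0\qquad\text{for }\ord b>0 .
\end{equation}
This implies $\ell_1\le0$ on the support of $\Lambda(X)\Phi_s$, so $\Lambda(X)\Phi_s=c_v\Phi^\circ$. By Lemma \ref{supp}, $c_v$ is a polynomial in $q^{-s/N}$. Its stated value, which involves only $X$, follows from $\Phi_s(1)=1$.

Put $y_0=z_1^*$, $y_0^*=z_1$, $Y_+=\<y_0,\dots,y_r\>$ and
$$\mathcal C=Y_+\wedge\<z_n,z_0,z_n^*,\dots,z_2^*\>\ \oplus\ Y_+\wedge Y_+ .$$
The integrations in \eqref{Phi} and in $J$ together run over $\mathcal C$ and over $y_0\wedge\<z_2,\dots,z_r\>$. The latter group lies in $P$ and is the domain of integration in $\Psi$. Exactly $N+1$ coordinates of $\mathcal C$ involve $y_0$. Moving $b$ to the left, we get
\begin{equation}\label{J}
J\Phi_s(b,h')=|b|^{\frac N2+n+\frac sN-(N+1)}\int_{\mathcal C}\Psi_{f(uh')}(b)\,du .
\end{equation}
The function $\ell_N(uh')$ is proper on $\mathcal C$, because orbits of unipotent groups in $\bigwedge^NV$ are closed. So each power of $q^{-s/N}$ in \eqref{J} comes from an integral over a compact set, which is an $\OO^\times$-fixed vector of $\tau_v\otimes\xi_v$.

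At $b=\varpi^N$ the power of $|b|$ in \eqref{J} equals $q^nX$. Hence, by Lemma \ref{fe}, $(1-XD)J\Phi_s$ is a combination of $J^*$ and $D^{-1}J^*$, where $J^*$ is \eqref{J} with $\Psi^*$ in place of $\Psi$. It is enough to show that $J^*$ vanishes for $\ord b>0$.

Let $U''$ be the unipotent radical of the stabilizer of $\<y_0\>\subset\dots\subset Y_+$. Define $\psi''$ by \eqref{psi'}, with the sum starting at $i=0$. In the reordered basis $z_2,\dots,z_r,e+w,y_r^*,\dots,y_0^*$ of $Z$, the group $U''\cap P$ is upper unipotent and $\psi''$ is the Whittaker character. Moreover $\mathcal C$ represents $(U''\cap P)\bs U''$. Therefore
$$\Phi^+(g)=\int_{\mathcal C}\WW_f(w_1ug)\,du$$
transforms by $\psi''$ under $U''$, and it is right $\K_v^G$-invariant.

The domain of integration in $\Psi^*$ is $Y\wedge z_1$. It is a unipotent subgroup of $GL(Y_+)$ and it normalizes $\mathcal C$. So $J^*(b,h')$ is an integral of values $\Phi^+(mh')$ with $m\in\wt{GL}(Y_+)$ and $\det m=b^{-1}$. Let $\nu_0,\dots,\nu_r$ be the valuations of the diagonal part of $m$ in the Iwasawa decomposition. The element $h'$ commutes with $GL(Y_+)$ and with $y_r\wedge e$. Hence $\Phi^+(mh')=0$ unless $\nu_0\ge\dots\ge\nu_r\ge0$. In that case $\ord b=-\sum\nu_i\le0$. This proves \eqref{goal}.
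\end{proof}

The next lemma will identify the Hecke eigenvalues of a residue.

\begin{lem}\label{atom}
Let $\nu$ be a finite, purely atomic, complex measure on the unitary unramified dual of $\wt H_v$. Suppose that $(\mathsf T\Phi_{-n})(1)=\int\mathsf T\,d\nu$ for all $\mathsf T\in\HH_v$. Then $\nu$ is the unit mass at $\omega_v$.
\end{lem}
\begin{proof}
We first show that $\sigma_v$ is not purely atomic. Put $p_k=\sum_i(\beta_i^k+\beta_i^{-k})$. By Theorem \ref{unram},
$$\sum_{k\ge1}X^k\int p_k\,d\sigma_v=-X\,\frac{(\Lambda'(X)\Phi_s)(1)}{c_v(X)},$$
and this is rational by Lemma \ref{supp}. The left side is the Cauchy transform of a positive measure on the unit circle, and every atom of that measure gives a singularity. So $\sigma_v$ has finitely many atoms. Its support is infinite, because the support of $J(h_k\Phi^\circ)$ reaches exactly $\ord b=Nk$, so that the $h_k\Phi^\circ$ are linearly independent.

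Now take $s=-n$, so $X=q^{n-1/2}$. Theorem \ref{unram} and the Stone--Weierstrass theorem give $\Lambda(X)\nu=c_v(X)\sigma_v$. The left side is purely atomic, so both sides vanish. We finish by part 2 of Lemma \ref{hecke} and by $\Phi_{-n}(1)=1$.
\end{proof}

\section{An analysis of Bessel coefficients of an Eisenstein series}\label{eis}
All sections $f$ of $I(s)$ are now holomorphic and smooth, and equal to the normalized spherical section outside $S$. Let $E(f,s)$ be the Eisenstein series on $\wt G(\A)$. For its continuation see \cite{MW}, and see \cite{La} for smooth sections; the cover is trivial at infinity. We write $\Phi_f$ also for the adelic integral \eqref{Phi}.

Let $\MM_S$ be the analog of $\MM_v$ over $F_S$. For $\Phi\in\MM_S$ put
$$P_\Phi(h)=\sum_{\gamma\in R(F)\bs H(F)}\Bigl(\Phi\otimes\bigotimes_{v\notin S}\Phi_v^\circ\Bigr)(\gamma h).$$
Here a value in $\xi$ is evaluated at the identity of $\wt T(\A)$. As $[R]$ is compact, $P_\Phi$ has compact support. If $\varphi$ is smooth and unramified outside $S$, then
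\begin{equation}\label{unfold}
\<\varphi,P_\Phi\>=\mathrm{vol}(a)\<B_a\varphi,\Phi\>_S,\qquad
\<B_a\varphi,\Phi\>_S=\int_{R_S\bs H_S}\<B_a\varphi(\cdot\,h),\Phi(h)\>_{[T]}\,dh .
\end{equation}
The constant $\mathrm{vol}(a)$ is the volume of $[R]$ for the product of the chosen measure on $R_S$ with the measures giving each $R_v\cap\K_v$ volume one.

\subsection{Unfolding}
\begin{thm}\label{poinc}
For every $\Phi\in\MM_S$ there is a section $f$ with $\Phi_{f_S}=\Phi$ for all $s$, such that for $\mathrm{Re}(s)\gg0$
\begin{equation}\label{LP}
B'E(f,s)=\prod_{v\notin S}c_v(q_v^{-s-1/2})\cdot\prod_{v\notin S}\Lambda_v(q_v^{-s-1/2})^{-1}\,P_\Phi .
\end{equation}
\end{thm}
\begin{proof}
Restriction of Whittaker functions to the mirabolic subgroup identifies a subspace $\tau_v^\circ\subset\tau_v$ with all smooth functions of compact support modulo the unipotent subgroup. See \cite{BZ}, and \cite{Ke} for the complex places, where $\tau_v$ is a unitary generic representation of the linear group. At a finite place we take the bottom piece of the Bernstein--Zelevinsky filtration, which has no non-zero ordinary Jacquet modules.

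Choose a smooth function on $U'_S\wt H_S$, equivariant under $(U'\cap P)R$ and of compact support modulo this group, whose integral \eqref{Phi} is $\Phi$. The image of $P\cap U'H$ in $GL_N$ lies in the mirabolic subgroup. By induction in stages our function is the restriction of $\WW_{f_S}$, for a section $f_S$ which is supported in $PU'H$ and takes values in $\tau_S^\circ\otimes\xi_S$ on $U'H$.

For this section only the open orbit contributes, and
$$B'E(f,s)(h)=\sum_{\gamma\in(H\cap P)(F)\bs H(F)}\ \int_{(U'\cap P)(F)\bs U'(\A)}f(u\gamma h)\,\psi'(u)^{-1}du .$$
The integral over $[U'\cap P]$ is the Whittaker integral along the last $r$ columns of $GL_N$. Expand it along the mirabolic subgroup of $GL_n$, column by column. The degenerate terms factor through ordinary Jacquet modules, so they vanish by our choice at a finite place of $S$. By Section \ref{groups} the remaining terms give $\sum_{R(F)\bs H(F)}\Phi_f(\gamma h)$. Now apply Theorem \ref{unram}. The $L^1$-norm of $h_k$ is at most $q^{Ck}$, so everything converges absolutely for large $\mathrm{Re}(s)$.
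\end{proof}

\subsection{The residue}
Let $M(s):I(s)\to I(-s)$ be the intertwining operator. Outside $S$ we give the integral points of $U_P$ volume one.

\begin{lem}\label{res}
The series $E(f,s)$ has at most a simple pole at $s=n$. Its residue $E_f^*$ has constant term $f^*=\mathrm{Res}_{s=n}M(s)f$ along $P$. The section $f^*\in I(-n)$ is spherical outside $S$, it is non-zero for some $f$, and
\begin{equation}\label{fstar}
f_S^*=C\,\frac{L^S(1,\chi_a)}{L^S(N+1,\chi_a)}\,M_S(n)f_S
\end{equation}
with $C>0$ independent of $a$. At a good place $E_f^*$ generates a multiple of $\theta_V$.
\end{lem}
\begin{proof}
This is the usual construction of a theta representation; compare Section II.1 of \cite{KP}. Our series is a residue of the Borel Eisenstein series with exponents $s_i/N$, along $s_i=s+n-i$. The rank one subgroups are $N$-fold covers of $SL_2$ over $F$ and over $K_a$. Outside $S$ they meet $\K_v^G$ in their integral points, also at the places dividing $a$. By the rank one formula of \cite{KP} they contribute
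$$\frac{\zeta^S_F(s_i\pm s_j)}{\zeta_F^S(1+s_i\pm s_j)}\qquad\text{and}\qquad\frac{\zeta^S_{K_a}(s_i)}{\zeta^S_{K_a}(1+s_i)} .$$

At $s=n$ we have $(s_i)=(N,\dots,1)$. This point is in the open positive chamber, where the local operators are holomorphic and non-zero. The singular hyperplanes through it are simple and belong exactly to the simple roots. So only the long Weyl element contributes to the constant term of the full residue. This gives the constant term and the local components. In $M(s)$ the factors over $K_a$ multiply to $\zeta_{K_a}^S(s-r)/\zeta^S_{K_a}(s+n)$. The factors over $F$ are positive at $s=n$ and do not involve $a$.
\end{proof}

Put $\varphi_f=B'E_f^*$. It is a function of uniform moderate growth on $H(F)\bs\wt H(\A)$.

\begin{lem}\label{closed}
We have $B_a\varphi_f=\Phi_{f^*}$, and this is non-zero for some $f$.
\end{lem}
\begin{proof}
We must compute the coefficient of $E_f^*$ along $(U'U,\psi'\psi_a)$. Let $\mathsf h$ be the element of the Lie algebra $\mathfrak g$ of $G$ which has eigenvalue $2(n-i)$ on $y_i$ and $z_i$ for $1\le i\le r$, the opposite eigenvalues on their duals, and zero on $\<e,w,V_0\>$. Let $N_{\mathsf h}$ be the sum of its positive eigenspaces in $\mathfrak g$. Our character is $\psi(\frac12\mathrm{tr}(\mathsf f\log u))$, where
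$$\mathsf f=\sum_{i<r}\bigl(z_{i+1}\wedge z_i^*+y_i^*\wedge y_{i+1}\bigr)+w\wedge z_r^*-a^{-1}y_r^*\wedge e .$$
The same formula defines a character of $N_{\mathsf h}$. The element $\mathsf f$ has type $(N,N,1,1)$, and $\mathsf h$ is neutral for it.

Put $C=U'U\cap N_{\mathsf h}$ and $y_{r+1}^*=e$. For $0\le d<r$ let
$$\XX_d=\<y_{j+d}\wedge z_j^*\>_{1\le j\le r-d},\qquad\YY_d=\<z_j\wedge y^*_{j+d+1}\>_{1\le j\le r-d},\qquad\XX=\prod\XX_d .$$
Then $U'U=C\XX$ and $N_{\mathsf h}=C\prod\YY_d$. The groups $\XX_d$ and $\YY_d$ have weights $-2d$ and $2d+2$. They normalize $C\prod_{k<d}\XX_k\prod_{k>d}\YY_k$ and its character, and their pairing is triangular with $\pm1$ on the diagonal. We exchange them for $d=r-1,\dots,0$. Our coefficient becomes the integral over $\XX(\A)$ of the coefficient along $N_{\mathsf h}$.

Let $u_0=\exp\bigl(a\sum_i(-1)^{r-i}y_i\wedge z_i^*\bigr)\in U'(F)$. One checks that $\mathsf fu_0x_i=u_0x_{i+1}$, with $x_{N+1}=0$, and that $\mathsf fV_0=0$. The isometry which is $1$ on $W$ and $-1$ on $W^\perp$ commutes with $\mathsf f$ and $\mathsf h$, and takes $u_0Z$ to a dual isotropic space. So $\mathsf f$ is regular nilpotent in the factor $GL(u_0Z)$ of a Levi subgroup of $P_0=u_0Pu_0^{-1}$.

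Add to $\mathsf h$ a large even multiple of the identity of this factor. We obtain a Whittaker pair, in the sense of \cite{GGKPS}, whose coefficient is $\WW_{f^*}(u_0^{-1}g)$. It is non-zero when $E^*_f\ne0$, since $\tau$ is generic. Every orbit larger than $(N,N,1,1)$ has a block of size greater than $N$. By \eqref{small} at one good place, $E_f^*$ has no coefficient for such an orbit.

Theorem B of \cite{GGKPS}, which is proved for covers, applies in exactly this situation. As all eigenvalues are even, it states that the coefficient along $N_{\mathsf h}$ is the integral of $\WW_{f^*}(u_0^{-1}ug)$ over the adelic points of $(N_{\mathsf h}\cap P_0)\bs N_{\mathsf h}$, against the inverse of the character. The neutral coefficient is also non-zero (Section 1.2 of \cite{GGKPS}), and by root exchange so is ours on the residual representation.

The last quotient has dimension $r^2+2r$, and $\dim\XX=r(r+1)/2$. The sum is $(3r^2+5r)/2$. This is the dimension of $(U'\cap P)\bs U'$, and hence of $(U'U\cap P_0)\bs U'U$. It follows that $U'U\cap P_0\subset C$ and that $C$ is transitive on $(N_{\mathsf h}\cap P_0)\bs N_{\mathsf h}$. So the two integrals combine into one over $(U'U\cap P_0)\bs U'U$. After translation by $u_0$ this is \eqref{Phi} for $f^*$, which converges absolutely by Lemma \ref{supp}. It is a product of local integrals and $\Phi_{-n}(1)=1$ outside $S$. So it is non-zero already for some $f$ which is spherical outside $S$.
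\end{proof}

Let $\Pi$ be the orthogonal projection onto $\Theta$.

\begin{lem}\label{L2}
The function $\varphi_f$ is square-integrable, and $\<\varphi_f,P_\Phi\>=\<\Pi\varphi_f,P_\Phi\>$ for all $\Phi\in\MM_S$.
\end{lem}
\begin{proof}
Fix a good place. Since $\theta_1$ is invertible, the Iwahori invariants of $(\theta_V)_{U',\psi'}$ inject into the Jacquet module of Lemma \ref{jacq}. By that lemma $\theta_1$ acts on them by $|\varpi^N|^{r-N/2}=q^{n-1/2}$. By part 3 of Lemma \ref{hecke}, $\theta_\lambda\varphi_f=q^{\<\lambda,\varrho\>}\varphi_f$.

Consequently the constant term of $\varphi_f$ along any standard parabolic subgroup transforms by $\delta^{1/2}(\varpi^{N\lambda})q^{\<\lambda,\varrho\>}$ under those $\varpi^{N\lambda}$ which are central in the Levi subgroup. These exponents are strictly negative on the closed positive chamber, away from the origin. Approximation by constant terms (I.2.12 of \cite{MW}) shows that $\varphi_f$ is square-integrable. The Satake parameter at our place is non-constant on each continuous family of Eisenstein series. So the eigenfunction $\varphi_f$ lies in the discrete spectrum.

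Write $\varphi_f=\sum\varphi_\chi$, an orthogonal sum over characters $\chi$ of $\otimes_{v\notin S}\HH_v$. By \eqref{unfold} and Lemma \ref{closed}, for $\mathsf T=\otimes\mathsf T_v$ we have
$$\sum_\chi\chi(\mathsf T)\<\varphi_\chi,P_\Phi\>=\<\varphi_f,P_\Phi\>\prod_v(\mathsf T_v\Phi_{v,-n})(1).$$
The sum converges absolutely. Take first $f$ and $\Phi$ with $\<\varphi_f,P_\Phi\>\ne0$, and one place at a time. Lemma \ref{atom} gives $(\mathsf T_v\Phi_{v,-n})(1)=\omega_v(\mathsf T_v)$ for every $v\notin S$. For arbitrary $f$ and $\Phi$ the measure on the left is therefore concentrated at $\otimes\omega_v$.
\end{proof}

\section{The coefficients of theta functions}\label{last}
We now compute the residue of \eqref{LP} spectrally, follow the dependence on $a$, and deduce the results of the introduction. Put
\begin{equation}\label{euler}
\mathcal E(a)=L^S(N+1,\chi_a)^{-1}\prod_{v\notin S}\int\Lambda_v(q_v^{-n-1/2})^{-1}d\sigma_v .
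\end{equation}
The integral lies between the numbers $(1\pm q_v^{-n-1/2})^{-2n}$. As $n\ge2$, $\mathcal E(a)$ is bounded above and below by positive constants.

\subsection{The mass formula}
\begin{thm}\label{mass}
Let $\Phi\in\MM_S$ and let $f$ be as in Theorem \ref{poinc}. With $\varphi$ running over an orthonormal basis of smooth vectors in $\Theta$,
$$\sum_\varphi|\<B_a\varphi,\Phi\>_S|^2=C'\,\mathcal E(a)\,\frac{L^S(1,\chi_a)}{\mathrm{vol}(a)}\,\<\Phi_{M_S(n)f_S},\Phi\>_S ,$$
where $C'>0$ is independent of $a$. The two sides are non-zero for some $\Phi$.
\end{thm}
\begin{proof}
By part 1 of Lemma \ref{hecke}, the Dirichlet series of operators in \eqref{LP} is dominated in norm, term by term, by its value on $\Theta$. This value is
$$Z(s)=\prod_{j=1-n}^n\zeta_F^S(s+j).$$
It converges for $\mathrm{Re}(s)>n$ and has a simple pole at $s=n$. The scalar product $c(s)=\prod c_v$ is holomorphic and non-zero near the real ray $s\ge n$. By analytic continuation against test functions, \eqref{LP} holds in $L^2$ for real $s>n$.

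Hence $(s-n)B'E(f,s)$ stays bounded in $L^2$ as $s$ decreases to $n$. It converges to $\varphi_f$ locally uniformly, and so weakly. Applying $\Pi$ gives
$$\Pi\varphi_f=c(n)\,\mathrm{Res}_{s=n}Z(s)\cdot\Pi P_\Phi .$$
Pair this with $P_\Phi$. By \eqref{unfold}, $\|\Pi P_\Phi\|^2$ is $\mathrm{vol}(a)^2$ times the sum in the theorem. By Lemmas \ref{L2} and \ref{closed}, $\<\Pi\varphi_f,P_\Phi\>=\mathrm{vol}(a)\<\Phi_{f^*_S},\Phi\>_S$. Now use \eqref{fstar}.

For the last assertion take any section $f'$ with $B_a\varphi_{f'}\ne0$, and then $\Phi$ with $\<\varphi_{f'},P_\Phi\>\ne0$. By Lemma \ref{L2}, $\Pi P_\Phi\ne0$.
\end{proof}

\subsection{Dependence on $a$}
Let $a=a_0c^2$ as in the introduction. Objects attached to $a_0$ get the index $0$. We have $g_aw_0=c^{-1}w$. So conjugation by $g_a$ carries $R_S$, $\psi_{a_0}$ and $\xi_S$ for $a_0$ to those for $a$. We use it to transport a fixed measure on $R_S$. For $\Phi_0$ in the space $\MM_S$ of $a_0$, put $\Phi_a(h)=\Phi_0(g_a^{-1}h)$.

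\begin{lem}\label{scale}
There is a non-zero positive semi-definite form $Q_0$, depending only on $a_0$, such that
$$|c|^{r(r+2)}\sum_\varphi|\<B_a\varphi,\Phi_a\>_S|^2=\mathcal E(a)\,Q_0(\Phi_0).$$
\end{lem}
\begin{proof}
We ignore positive constants which depend only on $a_0$. First we compute $\mathrm{vol}(a)$. The group $U$ contributes $\delta_U(g_a)^{-1}=|c|^{r(r+2)}$. Write $T$ as $x^2-ay^2=1$, with the invariant form $dy/x$. For $v\notin S$ this form gives $T_v\cap\K_v$ the volume $L_v(1,\chi_a)^{-1}$; for $v\mid a$ this subgroup is defined by $x\equiv1$. At $S$ the transported measure is $|c|\,|dy/x|$. The Tamagawa number of $T$ is $2$. Hence
$$\mathrm{vol}(a)=|c|^{r(r+2)+1}L^S(1,\chi_a).$$

Next, extend $g_a$ to an isometry $g$ between the two spaces $V$ over $F_S$, by $e_0\mapsto c^{-1}e$ and $y_i^*\mapsto c^{-1}y_i^*$. It transports $(U',\psi')$, and it sends $x_{i,0}$ to $c^{-1}x_i$. As $c$ is an $N$-th power, it induces the identity on $\wt{GL}_N$. So it transports $I_S(s)$ and the integral \eqref{Phi}. The Jacobian in \eqref{Phi} is the same for $s$ and $-s$, and cancels.

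It remains to compare the operators $M_S(s)$. Use the Weyl element which interchanges $Z$ with its $T$-stable dual, matching dual bases, and acts on $V_0$ by $z_0\mapsto-z_0$. The measure on $U_P$ is given by the basis $x_i\wedge x_j$, $x_i\wedge z_0$, $x_i\wedge(z_n-\frac a2z_n^*)$. Under $g^{-1}$ these vectors are multiplied by $c^2$, $c$ and $c^2$. The Jacobian is $|c|^{-N(N+2)}$. The Weyl element is changed by the scalar $c^2\in GL_N$, which contributes $|c|^{N(N+1)+2s}$. The product is $|c|^{2s-N}$, and at $s=n$ it is $|c|$.

The lifts of the Weyl elements may introduce a further constant of absolute value one. It equals $1$, because the expression in Theorem \ref{mass} is non-negative and not identically zero for both $a$ and $a_0$. Substituting in Theorem \ref{mass} gives the lemma.
\end{proof}

\subsection{Proof of the main results}
\begin{proof}[Proof of Theorem B]
Let $\varphi$ be a theta function. At each $v\notin S$ it generates $\theta_W$. By part 2 of Lemma \ref{jacq}, the function $A_\varphi(a,\cdot)$ is invariant under $T_v^N$ at the good places. At almost all other places $T_v\subset\K_v$. The function is also invariant under $T(F)$. By weak approximation for $T$ it is invariant under $T(\A)^N$, so it lies in $\xi^\K$. Lemma \ref{torus} gives the first assertion. It also reduces the formula to
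\begin{equation}\label{HS}
\sum_\varphi\|A_{\rho(\kappa)\varphi}(a,\cdot)\|^2_{[T]}=Q(\kappa)\,\mathcal E(a).
\end{equation}

Identify $\xi^\K$ with the space $\xi_S$ for $a_0$, and let $\eta$ run over an orthonormal basis of it. Let $\Phi_0^\eta\in\MM_S$ be the average of $\bar\kappa\otimes\eta$ over the group $\wt R_S$ for $a_0$. Then
$$\<A_{\rho(\kappa)\varphi}(a,\cdot),\eta\>=|c|^{r(r+2)/2}\<B_a\varphi,\Phi^\eta_a\>_S .$$
So Lemma \ref{scale} gives \eqref{HS} with $Q(\kappa)=\sum_\eta Q_0(\Phi_0^\eta)$. The functions $\Phi_0^\eta$ span $\MM_S$ as $\kappa$ and $\eta$ vary, so $Q\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem A]
The ratio of $\#\Cl(K_a)[N]$ to $\#\Cl_S(K_a)[N]$ lies between $1$ and $N^{2|S|}$. By the Dixmier--Malliavin theorem a theta function is a finite sum of vectors $\rho(\kappa)\varphi$ with $\varphi\in\Theta$. Dropping all terms but one in Theorem B gives the upper bound.

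For the lower bound fix $a_0$. Attach to $\kappa$ the Hilbert--Schmidt operator $\varphi\mapsto\mathcal E(a)^{-1/2}A_{\rho(\kappa)\varphi}(a,\cdot)$. By \eqref{HS} this embeds the completion of $C_c^\infty(\wt H_S)$ for $Q$, isometrically and equivariantly, in a finite sum of copies of the dual of $\Theta$. The completion is non-zero and does not depend on $a$.

The space $\Theta$ lies in the discrete spectrum, so it is a sum of irreducible representations $\pi$ of $\wt H_S$ with finite-dimensional multiplicity spaces $m_\pi$. Choose $\pi$ whose dual occurs in the completion, and a non-zero vector $\phi\in\pi$. Put $\Theta_0=\phi\otimes m_\pi$. The projection defined by $\phi$ commutes with all equivariant maps. Hence the sum \eqref{HS}, restricted to a basis of $\Theta_0$, equals $Q'(\kappa)\mathcal E(a)$ with a non-zero form $Q'$ which is independent of $a$.

Fix $\kappa$ with $Q'(\kappa)>0$. For $t_0$ in the group $\wt T_S$ of $a_0$ we have $A_\varphi(a,g_at_0g_a^{-1})=A_{\rho(t_0)\varphi}(a)$. Let $\varphi$ run over a basis of $\Theta_0$ and $t_0$ over representatives modulo $N$-th powers. By Lemma \ref{torus}, the finitely many functions $\rho(t_0)\rho(\kappa)\varphi$ satisfy the lower bound in the class of $a_0$. We take their union over the classes.
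\end{proof}

Corollary D follows at once. Indeed $|a|_S$ and $|\mathrm{disc}\,K_a|$ have the same order of magnitude, and $\#\Cl(K_a)\ll_\epsilon|\mathrm{disc}\,K_a|^{1/2+\epsilon}$.

\end{document}
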